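\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Sing}{Sing}
\renewcommand{\Re}{\operatorname{Re}}

\title[Green functions on the leaves of plane foliations]%
{Invariant curves, logarithmic forms, and Green functions on the leaves
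of plane foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Dinh and Sibony asked whether the transcendental leaves of a foliation of
$\CP^2$ of degree at least two, with hyperbolic singularities and an
invariant line, have Green functions.  We prove that they do, and that the
same holds whatever the invariant algebraic curves are.  This follows from
a classification.  Suppose that every singular point is hyperbolic or a
saddle, or only that this holds along one smooth invariant curve.  If a
single transcendental leaf has no Green function, then no leaf has one, and
this happens exactly when the foliation is a rational pullback of a linear
hyperbolic foliation.  Outside that case, every holomorphic map from a
parabolic Riemann surface that is tangent to the foliation has algebraic
image, with no restriction on the topology of the source.
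\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{Leaves and their function theory}
\label{subsec:intro-leaves}
Let $\F$ be a holomorphic foliation of degree $d$ on $\CP^2$, with finite
singular set.  A leaf is \emph{algebraic} if it lies in an algebraic curve,
and \emph{transcendental} otherwise.  A singular point is
\emph{non-degenerate} if both eigenvalues of a local defining vector field
are non-zero.  It is then \emph{hyperbolic} if their ratio is not real, and
a \emph{saddle} if their ratio is negative.

When $d\ge2$ and the singular points are non-degenerate, every leaf is
covered by the disk \cite{LinsNeto00}.  This says little about potential
theory on the leaf itself.  A Riemann surface is \emph{parabolic} if it has
no Green function, that is, if its Brownian motion is recurrent, and many
surfaces covered by the disk are parabolic.  Algebraic leaves, being compact
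surfaces with finitely many punctures, always are.

The known way to exclude parabolic leaves goes through currents.  A parabolic
leaf produces a positive closed current directed by $\F$
\cite{Burns-Sibony12}, and Brunella \cite{Brunella06} showed that there is no
such current if the singular points are hyperbolic and no algebraic curve is
invariant.  But a generic polynomial vector field on $\C^2$ leaves the line
at infinity invariant.  If the singular points are hyperbolic and that line
is the only invariant curve, then it carries every directed positive
$dd^c$-closed current \cite{Dinh-Sibony18}, and the argument yields nothing.
In their list of open problems, Dinh and Sibony ask the following
\cite[Problem~6.1]{Dinh-Sibony20}.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item
If $d\ge2$, the line at infinity is invariant, and all singular points are
hyperbolic, do the transcendental leaves have Green functions?
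\item
More generally, which leaves have Green functions when $\F$ directs a
non-zero positive closed current?
\end{enumerate}
For recent work on the ergodic questions in the same list, see \cite{Chen26}.

\subsection{Hyperbolic singularities}
\label{subsec:intro-hyp}
Our first result answers question (i) affirmatively.

\begin{theoremx}
\label{thm:hyp}
Let $\F$ be a foliation of degree $d\ge2$ on $\CP^2$ whose singular points
are all hyperbolic.  Then a leaf of $\F$ has a Green function if and only if
it is transcendental.
\end{theoremx}

The theorem concerns every leaf of every such foliation; nothing is assumed
about the invariant curves or their holonomy.  It fails for $d=1$, where the
transcendental leaves are copies of $\C$.  It also fails, in every degree, if
hyperbolicity is required only along the line at infinity
(Remark~\ref{rem:sharp}).

\subsection{Foliations with parabolic leaves}
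\label{subsec:intro-class}
These exceptions can be classified.  Call a singular point \emph{tame} if it
is hyperbolic or a saddle.  Resonant and non-linearizable saddles are allowed.

\begin{theoremx}
\label{thm:class}
Let $\F$ be a foliation on $\CP^2$ satisfying one of the following conditions.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item \label{Ha}
All singular points of $\F$ are tame.
\item \label{Hb}
There is a smooth invariant algebraic curve $C$ such that the singular points
of $\F$ on $C$ are tame.  Those off $C$ are arbitrary.
\end{enumerate}
Then the following are equivalent.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item \label{b1}
Some transcendental leaf is parabolic.
\item \label{b2}
All leaves are parabolic.
\item \label{b3}
$\F$ is defined by a form $\alpha\,dR_1/R_1+\beta\,dR_2/R_2$, where $R_1,R_2$
are rational functions and $\alpha,\beta\in\C$ are linearly independent
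over $\R$.
\end{enumerate}
\end{theoremx}

This answers question (ii) for the two classes \ref{Ha} and \ref{Hb}.  We do
not answer it for arbitrary singularities, where further examples appear
(Remark~\ref{rem:airy}).  The dividing line runs through the logarithmic
foliations: under either hypothesis, the transcendental leaves of
$\sum_j\lambda_j\,dF_j/F_j$ are parabolic when the group
$\sum_j\Z\lambda_j$ has rank two, and have Green functions when its rank is
larger.

McQuillan \cite{McQuillan98} and Brunella \cite{Brunella99} proved algebraic
degeneracy theorems for entire curves tangent to foliations.  P\u{a}un and
Sibony \cite{Paun-Sibony} carried the underlying value distribution theory
over to parabolic surfaces, with error terms that measure the Euler
characteristic of the source.  In our setting no control of the topology is
needed.

\begin{corollary}
\label{cor:curves}
Let $\F$ be as in Theorem~\ref{thm:hyp}, or let it satisfy \ref{Ha} or
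\ref{Hb} but not \ref{b3} of Theorem~\ref{thm:class}.  Then every holomorphic
map from a parabolic Riemann surface to $\CP^2$ that is tangent to $\F$ has
its image in an algebraic curve.
\end{corollary}

\subsection{The method}
\label{subsec:intro-method}
To show that a leaf $L$ has a Green function, we bound a local average of a
compactly supported function on $L$ by its Dirichlet energy.  The bound is
read off from the points where $L$ crosses a transversal to an invariant
curve $C$.  There are three sources for it.  If the holonomy of $C$ is not
abelian, these points contain a binary tree whose edges have bounded length.
They also contain one if a singular point on $C$ has a transcendental
separatrix, because that separatrix must return to $C$.  In the remaining
cases $\F$ is logarithmic, and for residues of rank at least three the points
contain a half of the lattice $\Z^2$.  That graph is recurrent, but each of
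its rows borders an infinite sector of $L$ at a hyperbolic singular point,
and the sectors make $L$ transient.

Several ingredients are borrowed.  Comparing a surface with a graph through
energy is a classical technique; see \cite{Lyons83,Kanai86}.  The returning
separatrix is treated like a resilient leaf in real codimension one
\cite{GLW88}.  The role of the sectors is analogous to that of the cusps in
the theorem of Lyons and McKean \cite{Lyons-McKean84} on the homology cover
of the thrice-punctured sphere.  The two criteria by which we recognize
logarithmic foliations come from Cerveau and Lins Neto \cite{Cerveau-LinsNeto91}
and from Camacho, Lins Neto and Sad \cite{CLS92}, and the residue computation
in \S\ref{sec:current} is a variant of Brunella's \cite{Brunella99,Brunella06}.

\subsection*{Organization}
Section~\ref{sec:prelim} fixes terminology and describes the leaves near a
tame singular point and near an invariant curve.  In
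Section~\ref{sec:current} a parabolic leaf is shown to force an invariant
curve.  The two tree constructions are in Section~\ref{sec:trees}, and
logarithmic foliations are studied in Section~\ref{sec:log}.  The main
results are assembled in Section~\ref{sec:proofs}, and
Section~\ref{sec:questions} records what remains open.

\section{Parabolic surfaces, tame points, and invariant curves}
\label{sec:prelim}

We recall the criterion for parabolicity that we use
(\S\ref{subsec:parabolic}), follow the leaves past a tame singular point
(\S\ref{subsec:tame}), and show that invariant curves attract all
transcendental leaves (\S\ref{subsec:curves}).  Standard facts on foliations
can be found in \cite{Brunella15,IY08}.  Leaves are always those of the
restriction of $\F$ to $\CP^2\setminus\Sing\F$.  By a \emph{holonomy map} we
mean a holomorphic map between open subsets of transversals each of whose
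germs is the holonomy along a path in a leaf.

\subsection{Parabolic surfaces}
\label{subsec:parabolic}
The energy of a smooth function $u$ on a Riemann surface $L$ is
$E(u)=\int_L\abs{\nabla u}^2$, computed in any conformal metric.  For
connected $L$ the following are equivalent \cite[Thm.~5.1]{Grigoryan99}:
$L$ is parabolic; every positive superharmonic function on $L$ is constant;
for each compact set $K\subset L$ there are functions
$u\in C_c^\infty(L)$ with $u=1$ on $K$ and $E(u)$ arbitrarily small.  Thus
$L$ has a Green function as soon as there are a relatively compact coordinate
disk $D\subset L$ and a constant $c$ with
\begin{equation}
\label{eq:hardy}
\abs{\text{mean of $u$ over $D$}}\le c\,E(u)^{1/2}
\qquad\text{for all }u\in C_c^\infty(L).
\end{equation}
Parabolicity passes to finite coverings, by pulling back the functions $u$.
It is unchanged by deleting or adding a closed discrete set, since positive
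superharmonic functions extend across such a set.

\subsection{Tame singular points}
\label{subsec:tame}
A tame point $p$ has exactly two separatrices, which are smooth and
transverse.  There are coordinates centered at $p$, valid near the bidisk
$\abs{x},\abs{y}\le3$, in which $\F$ is generated by
\begin{equation}
\label{eq:normal}
v=x\,\partial_x+\lambda y\,\bigl(1+xy\,a(x,y)\bigr)\,\partial_y,
\qquad\lambda\in\C\setminus[0,\infty).
\end{equation}
Indeed, taking the separatrices as axes and dividing by a unit gives
$x\partial_x+\lambda y(1+b)\partial_y$ with $b(0,0)=0$.  Linearizing the field
on the $y$-axis makes $b(0,y)=0$, and multiplying $y$ by
$\exp\bigl(-\lambda\int_0^xb(s,0)\,ds/s\bigr)$ makes $b(x,0)=0$ as well.  By
rescaling, we may take $a$ as small as we wish.  If $p$ is hyperbolic, we take
$a=0$, by Poincar\'e's linearization theorem.  The number $\lambda$ is the
\emph{index} of the separatrix $\{y=0\}$, whose holonomy has multiplier
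$e^{2\pi i\lambda}$.  Let $\Sigma=\{x=1\}$ and $\Sigma'=\{y=1\}$ be the
transversals to the two separatrices, with coordinates $y$ and $x$.

\begin{lemma}
\label{lem:corner}
Let $p$ be a tame singular point.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item \label{k1}
If a leaf has points off the axes that converge to $p$, then its closure
contains a regular point of each axis.
\item \label{k2}
There is $r\in(0,\frac12]$ with the following property.  For each
$\varepsilon>0$ and each sufficiently small $y_0\ne0$, there is an injective
holonomy map from $\{y_0e^s\mid\abs{s}<r\}\subset\Sigma$ into
$\{0<\abs{x}<\varepsilon\}\subset\Sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\lambda\notin[0,\infty)$, there is $\tau\in\C$ with
$\Re\tau<0<\Re(\lambda\tau)$.

\ref{k1} For $a$ small, the flow of $\tau v$ in positive real time decreases
$\abs{x}$ and increases $\abs{y}$ exponentially.  It takes a point
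$(x_0,y_0)$ near $p$, with $x_0y_0\ne0$, to a point with $\abs{y}=1$ and
$\abs{x}\le\abs{x_0}$.  In negative time it reaches a point with $\abs{x}=1$
and $\abs{y}\le\abs{y_0}$.

\ref{k2} Put $T=-\log\abs{y_0}/\Re(\lambda\tau)$, which tends to $\infty$ as
$y_0\to0$.  Choose a logarithm $w_0$ of $y_0$ with
$\abs{w_0+\lambda\tau T}\le\pi$.  For $\abs{w-w_0}<1$ we have
$-w/\lambda=\tau T+O(1)$, so both $\Re w$ and $\Re(-w/\lambda)$ are at most
$-cT$ for large $T$, with $c>0$ fixed.  Follow the leaf through $(1,e^w)$
along the path on which $\log y=(1-t)w$, $0\le t\le1$, and write
$\log x=-tw/\lambda+\delta(t)$.  Then $\delta(0)=0$ and
\[
\delta'(t)=\frac{w}{\lambda}\cdot\frac{xy\,a}{1+xy\,a}.
\]
While $\abs{\delta}\le1$, the path stays in the bidisk and
$\abs{xy}\le e^{1-cT}$, so $\delta'=O(Te^{-cT})$.  Hence, for large $T$, the
path exists up to $t=1$.  It defines a holonomy map
\[
e^w\longmapsto\exp\bigl(-w/\lambda+\delta_w\bigr)\in\Sigma'\setminus\{0\},
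\]
where $\delta_w$ is holomorphic in $w$ and tends to $0$ uniformly as
$T\to\infty$.  The values of this map tend to $0$ uniformly.  Put
$r=\min(\frac12,\abs{\lambda})$.  By Cauchy's estimate,
$\abs{d\delta_w/dw}\le1/(2\abs{\lambda})$ on $\abs{w-w_0}<r$ for large $T$.
On that disk the map $w\mapsto-w/\lambda+\delta_w$ is therefore injective,
with image of diameter at most $3<2\pi$, and so its exponential is injective
too.
\end{proof}

\subsection{Invariant curves}
\label{subsec:curves}
An irreducible invariant algebraic curve $C$ is \emph{tame} if all singular
points of $\F$ on $C$ are tame.  The singularities of $C$ are then ordinary
double points.  The \emph{holonomy group} of $C$ is that of the leaf
$C\setminus\Sing\F$.

\begin{lemma}
\label{lem:curve}
Let $C$ be a tame invariant curve.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item \label{c1}
$C$ passes through a hyperbolic singular point.  In particular, its holonomy
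group contains a contraction, which in a suitable coordinate is
$z\mapsto\mu z$ with $0<\abs{\mu}<1$.
\item \label{c2}
The closure of every transcendental leaf contains $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C=\{F=0\}$ have degree $m$ and $\delta$ double points.

\ref{c1} By the Camacho--Sad formula \cite{Camacho-Sad82}, the indices of the
branches of $C$ at the singular points of $\F$ add up to $m^2-2\delta$.  This
is at least $3m-2>0$, so the indices are not all negative, and one of them is
not real.  The corresponding multiplier has modulus different from $1$, and
Koenigs' theorem linearizes the holonomy.

\ref{c2} Let $K$ be the closure of a transcendental leaf $L$.  Since
$K\setminus\Sing\F$ is a union of leaves, it is enough to find one regular
point of $C$ in $K$.  Suppose there is none.  By
Lemma~\ref{lem:corner}\ref{k1}, near $C$ the set $K$ is then contained in
finitely many local separatrices, each crossing $C$ transversally at a smooth
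point of $C$.  For large $N$ there is a non-zero homogeneous polynomial $P$
of degree $mN$ that vanishes on $\Sing\F$ and whose restriction to each of
these separatrices vanishes to order greater than $N$ at $C$.  Indeed, these
are $O(N)$ linear conditions on a space of dimension greater than $N^2/2$.
On $\CP^2\setminus C$ put
\[
\psi([Z])=\log\frac{\abs{P(Z)}}{\abs{F(Z)}^N}
+\frac12\log\frac{\lVert Z\rVert^m}{\abs{F(Z)}} .
\]
This function is strictly plurisubharmonic where it is finite, and it tends
to $-\infty$ along $K$ at $C$ and at $\Sing\F$.  It is finite somewhere on
$L$, because $L$ is transcendental.  So $\psi|_K$ attains a finite maximum at
a regular point.  The leaf through that point lies in $K$, which contradicts
the maximum principle.
\end{proof}

\section{The closed current of a parabolic leaf}
\label{sec:current}

Under hypothesis \ref{Ha} of Theorem~\ref{thm:class}, we first have to produce
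an invariant curve.  For hyperbolic singularities the next statement follows
from \cite{Burns-Sibony12,Brunella06}.  We give a proof that includes saddles.

\begin{proposition}
\label{prop:current}
If all singular points of $\F$ are tame and some leaf $L$ is parabolic, then
$\F$ has an invariant algebraic curve.
\end{proposition}

\begin{proof}
Let $\omega=i\partial\bar\partial\log\lVert Z\rVert^2$ be the Fubini--Study
form.  Choose real functions $u_n\in C_c^\infty(L)$, equal to $1$ on a fixed
disk, with $E(u_n)\to0$.  The numbers $a_n=\int_Lu_n^2\,\omega$ are bounded
away from $0$.  Define positive currents by
$T_n(\varphi)=a_n^{-1}\int_Lu_n^2\,\varphi$.  For a smooth $1$-form $\theta$,
Stokes' formula and the Cauchy--Schwarz inequality give
$\abs{T_n(d\theta)}\le c_\theta\,(E(u_n)/a_n)^{1/2}$.  So a subsequence
converges to a positive closed $(1,1)$-current $T$ with $T(\omega)=1$.  Let
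$\sigma=T\wedge\omega$ be its trace measure.  For a $2$-form $\varphi$
supported off $\Sing\F$, we have $T(\varphi)=\int(\varphi/\omega)\,d\sigma$,
the ratio being taken along the leaves.  Hence $T$ can be applied to leafwise
forms with compact support off $\Sing\F$, and it vanishes on the leafwise
differentials of such forms.

By Lelong's inequality, balls of radius $\rho$ have $\sigma$-measure
$O(\rho^2)$.  If $\sigma$ charges a local separatrix, then $T$ dominates a
positive multiple of the current of integration on it.  By Siu's theorem
\cite{Siu74}, the set where the Lelong numbers of $T$ are at least a given
positive constant is analytic in $\CP^2$.  The separatrix then lies in an
invariant algebraic curve, and we are done.  Suppose, therefore, that
$\sigma$ charges no local separatrix.

Fix $p\in\Sing\F$ and coordinates as in \eqref{eq:normal}.  Let $\eta$ be the
leafwise holomorphic $1$-form with $\eta(v)=1$.  Its norm at distance $\rho$
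from $p$ is $O(1/\rho)$.  Take a cutoff function $\chi\ge0$ supported in the
unit ball and equal to $1$ near $p$.  Put
$\chi_\rho(x,y)=\chi(x/\rho,y/\rho)$ and, for $b$ smooth near $p$,
\[
I_\rho(b)=T(d\chi_\rho\wedge b\,\eta).
\]
As $\eta$ is closed on the leaves, $I=I_\rho(1)$ does not depend on $\rho$.
Lelong's inequality gives
\begin{equation}
\label{eq:residue}
I_\rho(b)=b(p)\,I+O(\rho).
\end{equation}
The smooth form $\theta_\varepsilon=\partial\log(\abs{x}^2+\varepsilon)$
restricts on the leaves to $\abs{x}^2(\abs{x}^2+\varepsilon)^{-1}\eta$.  Since
$T$ is closed and positive,
\[
i\,T(d\chi_\rho\wedge\theta_\varepsilon)
=T\bigl(\chi_\rho\,i\partial\bar\partial\log(\abs{x}^2+\varepsilon)\bigr)\ge0 .
\]
As $\sigma$ does not charge $\{x=0\}$, dominated convergence shows that
$iI\in[0,\infty)$.  The same argument with $y$ in place of $x$ gives
$iI_\rho\bigl(\lambda(1+xy\,a)\bigr)\in[0,\infty)$, hence
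$i\lambda I\in[0,\infty)$ by \eqref{eq:residue}.  But
$\lambda\notin[0,\infty)$, so $I=0$.

Now let $V$ be a homogeneous vector field on $\C^3$ that defines $\F$, and let
$\pi\colon\C^3\setminus\{0\}\to\CP^2$ be the projection.  The formula
\[
\theta\bigl(\pi_*V(Z)\bigr)=\langle V(Z),Z\rangle/\lVert Z\rVert^2
\]
defines a leafwise $(1,0)$-form $\theta$ off $\Sing\F$, since rescaling $Z$
multiplies $\pi_*V(Z)$ and the right side by the same factor.  Along an orbit
$Z(t)$ of $V$ we have $\theta=\partial\log\lVert Z(t)\rVert^2$, so
$d\theta=i\omega$ on the leaves.  Near each singular point $p$, we have
$\theta=b_p\eta$ with $b_p$ smooth.  Let $X_\rho$ be the sum of the cutoffs
$\chi_\rho$ at all singular points.  Then
\[
0=T\bigl(d((1-X_\rho)\theta)\bigr)
=i\,T\bigl((1-X_\rho)\,\omega\bigr)-\sum_pI_\rho(b_p).
\]
By \eqref{eq:residue}, the right side tends to $i$ as $\rho\to0$, a
contradiction.
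\end{proof}

\section{Binary trees in the leaves}
\label{sec:trees}

In \S\ref{subsec:energy} we pass from functions on a leaf to functions on its
intersection with a transversal, and show that a binary tree of holonomy
images gives a Green function.  Such trees are then built from non-abelian
holonomy (\S\ref{subsec:nonabelian}) and from a transcendental separatrix
(\S\ref{subsec:return}).

\subsection{Discretizing the energy}
\label{subsec:energy}
Let $\Sigma$ be a transversal disk and $\Delta\times\Sigma$ a flow box around
it, relatively compact in a larger one, where $\Delta$ is the unit disk.  For
a leaf $L$, a function $u\in C_c^\infty(L)$ and a point $z\in L\cap\Sigma$,
let $\bar u(z)$ be the mean of $u$ over the plaque $\Delta\times\{z\}$.  The
support of $u$ meets only finitely many plaques, so $\bar u$ has finite
support.  From here on, $c$ denotes constants independent of $u$.

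\begin{lemma}
\label{lem:energy}
Let $h$ be a holonomy map from an open subset of $\Sigma$ to $\Sigma$, and let
$K$ be a compact subset of its domain.  Then
\[
\sum_{z\in L\cap K}\abs{\bar u(h(z))-\bar u(z)}^2\le c\,E(u).
\]
\end{lemma}

\begin{proof}
By compactness, we may assume that $K$ is a small neighborhood of a point.
Then $h$ is given by one finite chain of flow boxes, beginning and ending with
$\Delta\times\Sigma$.  Each $z\in K$ determines a chain of plaques
$P_0(z),\dots,P_m(z)$, from the plaque of $z$ to that of $h(z)$, in which
consecutive plaques overlap in a disk of radius bounded below.  By the
Poincar\'e inequality, the means of $u$ over $P_j(z)$ and $P_{j+1}(z)$ differ
by at most a constant times the square root of the energy of $u$ on their
union.  For fixed $j$, the plaques $P_j(z)$ with $z\in K$ are pairwise
disjoint.  Summing over $j$ and $z$ gives the claim.
\end{proof}

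\begin{lemma}
\label{lem:tree}
Let $K\subset\Sigma$ be compact, and let $h_0,h_1$ be holonomy maps, defined
near $K$, that send $K$ into itself.  Suppose there is $z_0\in L\cap K$ such
that, for every $n$, the $2^n$ points
$h_{i_n}\circ\dots\circ h_{i_1}(z_0)$, $i_j\in\{0,1\}$, are distinct.  Then
$L$ has a Green function.
\end{lemma}

\begin{proof}
Let $Z_n$ be this set of $2^n$ points, and let $M_n$ be the mean of $\bar u$
over $Z_n$.  Then
\[
M_{n+1}-M_n=2^{-n-1}\sum_{i=0,1}\ \sum_{z\in Z_n}
\bigl(\bar u(h_i(z))-\bar u(z)\bigr).
\]
By Lemma~\ref{lem:energy} and the Cauchy--Schwarz inequality,
$\abs{M_{n+1}-M_n}\le c\,2^{-n/2}E(u)^{1/2}$.  As $\bar u$ has finite support,
$M_n\to0$.  Summing over $n$ gives
$\abs{\bar u(z_0)}=\abs{M_0}\le c\,E(u)^{1/2}$, which is \eqref{eq:hardy}.
\end{proof}

\subsection{Non-abelian holonomy}
\label{subsec:nonabelian}

\begin{proposition}
\label{prop:nonabelian}
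If $\F$ has a tame invariant curve with non-abelian holonomy group, then every
transcendental leaf has a Green function.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:curve}\ref{c1}, the group contains a contraction
$f(z)=\mu z$.  Replacing $f$ by a power, we may assume
$\abs{\mu}\le\frac1{10}$.  A germ that commutes with $f$ is linear, so some
element of the group does not commute with $f$.  Their commutator has the form
$g(z)=z+\gamma z^{k+1}+\cdots$ with $k\ge1$ and $\gamma\ne0$.  Put
$\xi(z)=-1/(k\gamma z^k)$ and $\Lambda=\mu^{-k}$, so that
\[
\xi(f(z))=\Lambda\,\xi(z),\qquad\xi(g(z))=\xi(z)+1+O(z).
\]
Let $K$ be a closed disk about $0$ so small that $h_0=f$ and $h_1=f\circ g$
send it into itself, and $\abs{\xi(g(z))-\xi(z)-1}\le\frac12$ on
$K\setminus\{0\}$.  By Lemma~\ref{lem:curve}\ref{c2}, a transcendental leaf
contains a point $z_0\in K\setminus\{0\}$.  Given a word $i_1\dots i_n$, put
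$z_j=h_{i_j}(z_{j-1})$.  Then
\[
\Lambda^{-n}\xi(z_n)=\xi(z_0)+\sum_{j=1}^n\Lambda^{1-j}e_j,
\]
where $e_j$ depends only on $i_1,\dots,i_j$, vanishes if $i_j=0$, and
satisfies $\abs{e_j-1}\le\frac12$ if $i_j=1$.  Suppose two words of length $n$
first differ at the $j$-th letter.  Their sums agree before the $j$-th term,
and their $j$-th terms differ by at least $\frac12\abs{\Lambda}^{1-j}$.  Since
$\abs{\Lambda}\ge10$, their later terms differ in total by at most
$\frac13\abs{\Lambda}^{1-j}$.  The two words thus give different points $z_n$,
and Lemma~\ref{lem:tree} applies.
\end{proof}

\subsection{A returning separatrix}
\label{subsec:return}

\begin{proposition}
\label{prop:return}
Let $C$ be a tame invariant curve.  Suppose that a separatrix of some singular
point $p\in C$ lies, apart from $p$, in a transcendental leaf $S$.  Then every
transcendental leaf has a Green function.
\end{proposition}

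\begin{proof}
Use the coordinates \eqref{eq:normal} at $p$, with $\{y=0\}\subset C$ and
$(0,1)\in S$, and let $\Sigma$, $\Sigma'$ and $r$ be as in
Lemma~\ref{lem:corner}.  After shrinking $\Sigma$, it has a coordinate $z$ in
which $f(z)=\mu z$, $\abs{\mu}<1$, is a holonomy map.  By
Lemma~\ref{lem:curve}\ref{c2}, the leaf $S$ meets $\Sigma$ at a point $z=s\ne0$
so close to $0$ that
\[
K=\{se^t\mid\abs{t}\le r/2\}
\]
is contained in $\Sigma$.  A path in $S$ from $(0,1)$ to this point gives an
injective holonomy map $h$ from a neighborhood of $0$ in $\Sigma'$ to
$\Sigma$, with $h(0)=s$.

Let $y_n$ be the $y$-coordinate of $f^n(s)$.  Since $y/z$ has a non-zero limit
at $0$, the set $f^n(K)$ lies in $\{y_ne^t\mid\abs{t}<r\}$ for large $n$.  By
Lemma~\ref{lem:corner}\ref{k2}, there are injective holonomy maps $D_n$ from
these disks to $\Sigma'\setminus\{0\}$ that tend to $0$ uniformly.  For large
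$n$, then,
\[
\varphi_n=h\circ D_n\circ f^n
\]
is an injective holonomy map defined near $K$.  The compact sets
$\varphi_n(K)$ converge to the interior point $s$ of $K$ and do not contain it.
We can therefore choose $n_0$, and then $n_1$, so that $h_0=\varphi_{n_0}$ and
$h_1=\varphi_{n_1}$ send $K$ onto disjoint subsets of $K$.  For any
$z_0\in K$, the point $h_{i_n}\circ\dots\circ h_{i_1}(z_0)$ determines $i_n$,
and by injectivity and induction it determines the whole word of length $n$.

It remains to see that a transcendental leaf $L$ meets $K$.  It meets
$\Sigma\setminus\{0\}$ arbitrarily close to $0$, by
Lemma~\ref{lem:curve}\ref{c2}.  Hence it meets $\Sigma'$ arbitrarily close to
$0$, by Lemma~\ref{lem:corner}\ref{k2}, and applying $h$ gives points of $L$
arbitrarily close to $s$.  Now Lemma~\ref{lem:tree} applies.
\end{proof}

\section{Logarithmic foliations}
\label{sec:log}

A foliation is \emph{logarithmic} if it is defined by a form
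\begin{equation}
\label{eq:log}
\Omega=\sum_{j=0}^k\lambda_j\frac{dF_j}{F_j},\qquad
\lambda_j\in\C^*,\quad\sum_{j=0}^k\lambda_j\deg F_j=0,
\end{equation}
where the curves $C_j=\{F_j=0\}$ are irreducible and distinct.  Every non-zero
closed rational $1$-form on $\CP^2$ with simple poles has this shape.  We call
the rank of the group $\sum_j\Z\lambda_j$ the \emph{rank} of $\Omega$.  We show
that the foliations not covered by \S\ref{sec:trees} are logarithmic
(\S\ref{subsec:recognize}), and then that the rank decides the type of their
leaves (\S\S\ref{subsec:ranktwo}--\ref{subsec:rankthree}).

\subsection{Two criteria}
\label{subsec:recognize}
The first criterion is essentially that of \cite{Cerveau-LinsNeto91}, and the
second follows the construction in \cite{CLS92}.

\begin{lemma}
\label{lem:log1}
Let $A$ be a non-empty finite union of tame invariant curves that contains
both separatrices of each singular point on it.  Then $\deg A=d+2$, and $\F$
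is logarithmic with polar curve $A$.
\end{lemma}

\begin{proof}
The curve $A$ has only ordinary double points, and they are exactly the
singular points of $\F$ on $A$.  Let $C$ be a component of degree $m$ and
geometric genus $g$, with $\delta$ double points.  The tangent bundle
$\mathcal O(1-d)$ of $\F$ maps to that of the normalization of $C$, with one
simple zero for each branch of $C$ at a double point of $A$.  Hence
\[
2-2g+(d-1)m=2\delta+m(\deg A-m).
\]
As $2-2g=3m-m^2+2\delta$, we get $\deg A=d+2$.  The foliation is defined by a
section of $\Omega^1_{\CP^2}(d+2)$ with isolated zeros.  Dividing it by an
equation of $A$ gives a rational $1$-form with polar curve $A$, and its poles
are logarithmic because $A$ is invariant.  A global logarithmic form with
poles on a normal crossing curve is closed \cite[Cor.~3.2.14]{Deligne71}.
\end{proof}

\begin{lemma}
\label{lem:log2}
Let $C$ be a smooth tame invariant curve with abelian holonomy group.  Then
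$\F$ is logarithmic, and $C$ is a component of the polar curve.
\end{lemma}

\begin{proof}
The coordinate $z$ that linearizes the contraction of
Lemma~\ref{lem:curve}\ref{c1} linearizes the whole group.  Transporting $z$
along paths in $C\setminus\Sing\F$ gives local first integrals that differ by
constant factors.  Their logarithmic differentials define a closed meromorphic
form $\Omega$ near $C\setminus\Sing\F$, with a simple pole of residue $1$
along $C$.

Let $p\in C$ be a singular point, with $C=\{y=0\}$ near $p$.  We may assume
$a=0$ in \eqref{eq:normal}: for a saddle, this is the theorem of Mattei and
Moussu \cite{Mattei-Moussu80} that a saddle is analytically linearizable if
the holonomy of one of its separatrices is.  Put
$\Omega_p=dy/y-\lambda\,dx/x$.  The ratio $\Omega/\Omega_p$ is a holomorphic
first integral near the punctured $x$-axis, equal to $1$ on that axis.  Its
restriction to $\{x=1\}$ is invariant under $y\mapsto e^{2\pi i\lambda}y$.  So
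it is constant if $\lambda\notin\Q$, and it is a holomorphic function of
$x^my^n$ if $\lambda=-m/n$ in lowest terms.  In both cases $\Omega$ extends
across $p$, with simple poles along the two axes.

A meromorphic function on a connected neighborhood of a curve in $\CP^2$ is
rational \cite{Barth68}.  Hence $\Omega$ extends to a closed rational form
defining $\F$.  Every component of its polar curve meets $C$, so all its poles
are simple.
\end{proof}

\subsection{Rank two}
\label{subsec:ranktwo}

\begin{lemma}
\label{lem:residues}
Let $\F$ be defined by \eqref{eq:log}, with $C_0$ tame.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item \label{r1}
The holonomy group of $C_0$ is abelian, and it contains elements with
multipliers $\exp(-2\pi i\lambda_j/\lambda_0)$ for all $j$.
\item \label{r2}
Some ratio $\lambda_j/\lambda_0$ is not real, so $\Omega$ has rank at least two.
\item \label{r3}
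If the rank is two, then $\Omega$ is as in Theorem~\ref{thm:class}\ref{b3}.
\end{enumerate}
\end{lemma}

\begin{proof}
The restriction of $\Omega$ to a transversal to $C_0$ is $\lambda_0\,dz/z$ in a
suitable coordinate.  Holonomy preserves this form, so it is linear in $z$.
At a smooth point of the polar curve, $\F$ is regular.  Thus at a singular
point of $\F$ on $C_0$ exactly two polar branches cross, one of $C_0$ and one
of some $C_j$, possibly with $j=0$.  The index of the first is
$-\lambda_j/\lambda_0$.  Every $C_j$ meets $C_0$, which proves \ref{r1}, and
\ref{r2} follows from Lemma~\ref{lem:curve}\ref{c1}.

For \ref{r3}, take a basis $\alpha,\beta$ of $\sum_j\Z\lambda_j$.  It is
linearly independent over $\R$, by \ref{r2}.  Write
$\lambda_j=a_j\alpha+b_j\beta$ with integers $a_j,b_j$.  Then
$\sum a_j\deg F_j=\sum b_j\deg F_j=0$, and we take $R_1=\prod F_j^{a_j}$ and
$R_2=\prod F_j^{b_j}$.
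\end{proof}

\begin{proposition}
\label{prop:ranktwo}
If $\F$ is defined by a form as in Theorem~\ref{thm:class}\ref{b3}, then all
its leaves are parabolic.
\end{proposition}

\begin{proof}
If $R=(R_1,R_2)$ is not dominant, all leaves are algebraic.  Otherwise $R$
restricts to a finite unramified covering $X\to Y$ between Zariski open subsets
of $\CP^2$ and $(\C^*)^2$.  On $X$, the foliation $\F$ is the pullback of the
foliation of $(\C^*)^2$ by the curves
$t\mapsto(x_0e^{\beta t},y_0e^{-\alpha t})$.  Let $L$ be a transcendental leaf.
Then $L\cap X$ is the complement of a closed discrete subset of $L$.  It is a
finite covering of the part of one of these curves that lies in $Y$, which is
the complement of a closed discrete subset of $\C$.  By
\S\ref{subsec:parabolic}, $L$ is parabolic.
\end{proof}

\subsection{Higher rank}
\label{subsec:rankthree}
Here the holonomy orbits grow polynomially, and Lemma~\ref{lem:tree} is not
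available.  We use instead the part of the leaf that lies near a hyperbolic
singular point.

\begin{proposition}
\label{prop:rankthree}
Let $\F$ be defined by a form \eqref{eq:log} of rank at least three, with
$C_0$ tame.  Then every transcendental leaf $L$ has a Green function.
\end{proposition}

\begin{proof}
Choose a hyperbolic point on $C_0$ and linear coordinates \eqref{eq:normal}
there, with $\{y=0\}\subset C_0$.  Choose $\kappa=\pm2\pi i$ so that
$\mu=e^{\lambda\kappa}$ has modulus less than $1$.  The holonomy group of $C_0$
on $\Sigma=\{x=1\}$ is abelian and contains $y\mapsto\mu y$, so it is linear in
$y$.  By Lemma~\ref{lem:residues}\ref{r1}, it has rank at least two.  It
therefore contains a map $y\mapsto\nu y$ with $\nu^k\notin\mu^{\Z}$ for all
$k\ne0$.

By Lemma~\ref{lem:curve}\ref{c2}, $L$ contains points $y_0\ne0$ of $\Sigma$ as
small as we wish.  For $k\ge1$, let $y_k$ be the point of $\nu^k\mu^{\Z}y_0$
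with $\abs{\mu y_0}<\abs{y_k}\le\abs{y_0}$.  The ratios $y_{k+1}/y_k$ belong to
a finite subset of $\nu\mu^{\Z}$ that does not depend on $y_0$.  If $y_0$ is
small, multiplication by each of these ratios, and by $\mu$, is a holonomy map
near the disk $\abs{y}\le\abs{y_0}$.  So the points $\mu^ny_k$, $k,n\ge0$, lie
in $L$, and they are distinct.

Let $u\in C_c^\infty(L)$, and define $\bar u$ by means of the plaques
$\{(e^t,ye^{\lambda t})\mid\abs{t}<1\}$.  For $j,k\ge0$ put
\[
m_j(k)=4^{-j}\sum_{4^j\le n<2\cdot4^j}\bar u(\mu^ny_k).
\]
Lemma~\ref{lem:energy} gives
$\sum_{k,n}\abs{\bar u(\mu^ny_{k+1})-\bar u(\mu^ny_k)}^2\le c\,E(u)$.  By the
Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:across}
\sum_k\abs{m_j(k+1)-m_j(k)}^2\le c\,4^{-j}E(u).
\end{equation}
We claim that, with $c$ again independent of $j$,
\begin{equation}
\label{eq:along}
\sum_k\abs{m_{j+1}(k)-m_j(k)}^2\le c\,E(u).
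\end{equation}

To prove the claim, let $Q=\{t\mid\Re t\le0,\ \Re(\lambda t)\le0\}$.  This is a
sector of positive angle, and the ray $[0,\infty)\kappa$ is one of its sides.
Let $Q'$ be the set of points at distance less than $1$ from $Q$.  For $y_0$
small, the maps
\[
\phi_k\colon Q'\to L,\qquad\phi_k(t)=(e^t,y_ke^{\lambda t}),
\]
are defined.  They are injective because $\lambda\notin\R$, and they have
disjoint images because $y_k/y_l\notin\mu^{\Z}$ for $k\ne l$.  So the energies
$E_k$ of the functions $u\circ\phi_k$ on $Q'$ add up to at most $E(u)$.

The number $\bar u(\mu^ny_k)$ is the mean of $u\circ\phi_k$ over the unit disk
about $n\kappa$.  By the trace and Poincar\'e inequalities on the
$1$-neighborhood of the segment $[n,n+1]\kappa$, it differs from the mean over
that segment by at most $cE_k^{1/2}$.  Hence $m_j(k)$ differs by at most
$cE_k^{1/2}$ from the mean $v_j(k)$ of $u\circ\phi_k$ over
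$[4^j,2\cdot4^j]\kappa$.  Next apply the same inequalities, on the fixed domain
$Q\cap\{\abs{t}<100\}$, to the function $t\mapsto u\circ\phi_k(4^jt)$.  Its
energy there is at most $E_k$, since energy is invariant under dilations, and
its means over the boundary segments $[1,2]\kappa$ and $[4,8]\kappa$ are
$v_j(k)$ and $v_{j+1}(k)$.  Thus $\abs{v_{j+1}(k)-v_j(k)}\le cE_k^{1/2}$.
Squaring and summing over $k$ proves \eqref{eq:along}.

Finally, let $M_j$ be the mean of $m_j(k)$ over $0\le k<2^j$, and let $M_j'$ be
the mean of $m_{j+1}(k)$ over the same range.  By \eqref{eq:along},
$\abs{M_j'-M_j}\le c\,2^{-j/2}E(u)^{1/2}$.  By \eqref{eq:across}, any two of the
numbers $m_{j+1}(k)$ with $0\le k<2^{j+1}$ differ by at most
\[
2^{(j+1)/2}\bigl(c\,4^{-j-1}E(u)\bigr)^{1/2},
\]
so $\abs{M_{j+1}-M_j'}\le c\,2^{-j/2}E(u)^{1/2}$ as well.  Since $\bar u$ has
finite support, $M_j=0$ for large $j$.  Summing over $j$ gives
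$\abs{\bar u(\mu y_0)}=\abs{M_0}\le c\,E(u)^{1/2}$, which is \eqref{eq:hardy}.
\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

We now combine the preceding sections, and then give two examples that show
the role of the hypotheses.

\subsection{Proof of Theorem~\ref{thm:class}}
\label{subsec:proofB}
The implication \ref{b3}$\Rightarrow$\ref{b2} is
Proposition~\ref{prop:ranktwo}.  For \ref{b2}$\Rightarrow$\ref{b1} we need only
know that there is a transcendental leaf.  This is clear if no algebraic curve
is invariant.  Otherwise Lemma~\ref{lem:curve}\ref{c1} provides a hyperbolic
singular point, and the nearby leaves off its separatrices are transcendental.

Assume \ref{b1}.  In case \ref{Hb}, the holonomy group of $C$ is abelian, by
Proposition~\ref{prop:nonabelian}.  By Lemma~\ref{lem:log2}, $\F$ is
logarithmic, with the tame curve $C$ among its poles.

In case \ref{Ha}, let $A$ be the union of all invariant algebraic curves.  It
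is non-empty, by Proposition~\ref{prop:current}.  It has finitely many
components, since each of them contains a separatrix by
Lemma~\ref{lem:curve}\ref{c1}.  By Proposition~\ref{prop:return}, it contains
both separatrices of each singular point on it.  By Lemma~\ref{lem:log1}, $\F$
is logarithmic with polar curve $A$, all of whose components are tame.

In both cases the rank is at most two, by Proposition~\ref{prop:rankthree}, and
\ref{b3} follows from Lemma~\ref{lem:residues}.\qed

\subsection{Proof of Theorem~\ref{thm:hyp}}
\label{subsec:proofA}
Algebraic leaves are parabolic.  Suppose that a transcendental leaf is
parabolic too.  By \S\ref{subsec:proofB} and Lemma~\ref{lem:log1}, $\F$ is
logarithmic, and its polar curve $A$ has degree $d+2$.  Off $A$ the foliation
has non-constant local holomorphic first integrals, which a hyperbolic singular
point does not have.  So all singular points of $\F$ lie on $A$, and they are
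double points of $A$.  Being non-degenerate, they number $d^2+d+1$.  Hence
\[
d^2+d+1\le\binom{d+2}{2},
\]
that is, $d\le1$, contrary to the hypothesis.\qed

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
Let $\varphi\colon Y\to\CP^2$ be non-constant and tangent to $\F$, with $Y$
parabolic.  The surface $Y'=Y\setminus\varphi^{-1}(\Sing\F)$ is connected and
parabolic, and $\varphi$ maps it holomorphically into one leaf $L$.  If $L$
were transcendental, it would have a Green function, by Theorem~\ref{thm:hyp}
or Theorem~\ref{thm:class}.  Its pullback would be a non-constant positive
superharmonic function on $Y'$, which is impossible.
\end{proof}

\subsection{Examples}
\label{subsec:examples}

\begin{remark}
\label{rem:sharp}
Let $F_0,F_1$ be linear forms and $F_2$ a form of degree $d\ge1$, defining
smooth curves in general position, and let $\alpha,\beta$ be linearly
independent over $\R$.  Consider the foliation defined by
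\[
\alpha\,d\log(F_1/F_0)+\beta\,d\log(F_2/F_0^{\,d}).
\]
On the invariant line $\{F_0=0\}$ it has $d+1$ singular points, so its degree
is $d$.  Their indices are $\alpha/(\alpha+d\beta)$ and
$\beta/(\alpha+d\beta)$, so they are hyperbolic.  Yet all leaves are parabolic,
by Proposition~\ref{prop:ranktwo}.  Thus the assumption on the finite singular
points in the question of Dinh and Sibony cannot be dropped.  By
Theorem~\ref{thm:class}, the foliations in \ref{b3} are the only exceptions
that dropping it creates.
\end{remark}

\begin{remark}
\label{rem:airy}
The solutions of the Riccati equation $dy/dx=y^2+x$ are meromorphic on $\C$,
so all leaves of the corresponding foliation are parabolic.  Comparing degrees
at infinity shows that no solution is rational.  The line at infinity is
therefore the only invariant algebraic curve, and the foliation is not
logarithmic.  So Theorem~\ref{thm:class} is false without a condition on the
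singular points.
\end{remark}

\section{Questions}
\label{sec:questions}

Three problems are left open by our results.  They concern other singularities
(Question~\ref{q:sing}), higher dimensions (Question~\ref{q:dim}), and bounded
harmonic functions (Question~\ref{q:liouville}).

\begin{question}
\label{q:sing}
Is every foliation of $\CP^2$ with a transcendental parabolic leaf transversely
projective, with poles allowed?  This holds for the foliations of
Theorem~\ref{thm:class} and for the one in Remark~\ref{rem:airy}.  Our arguments
do not cover saddle-nodes, degenerate points, or points with a positive
eigenvalue ratio on the invariant curve.  At the last of these,
Lemma~\ref{lem:corner}\ref{k1} already fails.
\end{question}

\begin{question}
\label{q:dim}
Does Theorem~\ref{thm:hyp} hold for foliations by curves on $\CP^n$, $n\ge3$?
It does when there is no invariant algebraic curve
\cite{Brunella06,Burns-Sibony12}.  In general an invariant curve is no longer a
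divisor, and the proof of Lemma~\ref{lem:curve}\ref{c2} does not apply.
\end{question}

\begin{question}
\label{q:liouville}
Do the transcendental leaves in Theorem~\ref{thm:hyp} carry non-constant
bounded harmonic functions?  The trees of \S\ref{sec:trees} show that Brownian
motion on such a leaf is transient, but they do not show that it can escape in
essentially different ways.
\end{question}

\end{document}
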